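# Worst-Case Exponents of Join Queries with $k$ Variables or $k$ Atoms via Bundles and Hypercuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of counting the answers to a join query on a database with $m$ tuples, which includes counting copies of a small pattern in a sparse graph. Elementary algorithms take time $m^{k/2+O(1)}$ if the query has $k$ variables, and also if it has $k$ atoms. We ask: (1) Is every query with $k$ variables as easy as $k$-Clique? (2) How small can the exponent be made for queries with $k$ atoms of arbitrary arity?

For (1), the answer is yes. Every query with $k$ variables, even with negations, can be counted in time $m^{\omega k/6+O(1)}$, where $\omega$ is the matrix multiplication exponent. This extends the Nešetřil–Poljak theorem to sparse inputs and is optimal under the $k$-Clique Hypothesis.

For (2), we give a deterministic combinatorial algorithm with running time $m^{k/3+o(k)}$. The best previous exponent was $0.429k$, for detection only (Chan, SODA 2023). We also prove that the largest submodular width of a query with $k$ atoms is $k/3+o(k)$, so our constant is the best that this width can give.

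Both algorithms build on the win-win argument between balanced cuts and bundles that Fischer, Künnemann and Redzic introduced for Maximum $k$-Coverage.

## 1 Introduction

Suppose we hold a large network and want to know how often a fixed $k$-vertex pattern occurs in it. Nešetřil and Poljak [NP85] showed that, on $n$-vertex graphs, every pattern can be handled in the time $n^{\omega k/3+O(1)}$ needed for a $k$-clique. On sparse graphs, however, the relevant parameter is the input size $m$. When $m\approx n$, their bound is worse than the elementary bound $m^{k/2+O(1)}$ (see Appendix A).

For cliques, the sparse bound $m^{\omega k/6+O(1)}$ is classical [KKM00, EG04]. Its proof uses that a low-degree vertex of a clique is adjacent to all the other vertices, which fails for general patterns. Beyond cliques, there are algorithms for particular small patterns [AYZ97, VWWY15, AK26] and a width measure that applies matrix multiplication query by query [AHS25]. We know of no bound below $m^{k/2}$ that holds for all patterns. The same gap exists for *join queries*, which ask for the assignments to some variables that satisfy several relational constraints, called *atoms*.

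> **Question 1:** In terms of the input size $m$, is every $k$-vertex pattern, and more generally every query with $k$ variables, as easy as $k$-Clique?

The other natural size parameter of a query is its number of atoms. A join of $k$ tables may have any number of variables, and meeting in the middle again gives $m^{k/2+O(1)}$.

This problem has a geometric form. Give each variable its own axis and view each tuple as an axis-parallel flat. The answers are then the $k$-cliques in an intersection graph of boxes. Chan [Cha23] detects such cliques in time $O(m^{0.429k+O(1)})$ in every fixed dimension. In database theory the benchmark is the *submodular width* [Mar13, ANS17], so it is also natural to ask how large this width can be.

> **Question 2:** How fast can we evaluate an arbitrary join of $k$ tables? What is the largest submodular width of such a query?

### 1.1 Our Results

Throughout, the query is fixed. Multiplicative constants may depend on it, while constants in exponents are absolute.

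**Question 1: Queries with $k$ variables.** We answer the first question for relations of all arities.

**Theorem 1.1.** *Let $\varphi$ be a quantifier-free formula with $k$ variables. Given a relational structure with at most $m$ elements and tuples, we can count the assignments satisfying $\varphi$ in time $m^{\omega k/6+O(1)}$. Under the $k$-Clique Hypothesis, this exponent is optimal up to the additive constant.*

In particular, the induced or non-induced copies of any $k$-vertex graph or hypergraph can be counted in this time. With the recent bound $\omega\le 9/4$ [Ope26a], the exponent is at most $0.375k+O(1)$.

The hyperclique hypothesis and the Exponential Time Hypothesis were both recently reported to be false [Fis26, Ope26b]. We use neither. Moreover, our algorithm is a black-box reduction to clique counting, so the comparison with cliques also has an unconditional form (Corollary 4.2).

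**Question 2: Queries with $k$ atoms.** Our second algorithm uses no matrix multiplication.

**Theorem 1.2.** *The answers to a join query with $k$ atoms, each with at most $m$ tuples, can be counted deterministically in time $m^{k/3+O(k^{5/6})}$. The same bound holds for weighted sums over any commutative semiring with unit-cost operations.*

**Theorem 1.3.** *For $k\ge3$, the largest submodular width of a join query with $k$ atoms is at least $k/3$ and at most $k/3+O(k^{5/6})$.*

Theorem 1.2 does not follow from Theorem 1.3, since counting in submodular-width time is listed as open in [ANS26]. We give a direct algorithm.

**Bonus question: Patterns among boxes.** Theorem 1.2 carries back to the geometric setting.

**Corollary 1.4.** *For every fixed $d$ and every $k$-vertex graph $H$, the induced copies of $H$ in the intersection graph of $n$ axis-parallel boxes in $\mathbb R^d$ can be counted in time $n^{k/3+O(k^{5/6})}$.*

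As in Chan's bound, the exponent does not depend on $d$. We make no claim that it is the best available when $d$ is small compared with $k$.

**Beyond our main questions.** The two optimality statements differ in strength. Theorem 1.1 has a conditional lower bound against all algorithms. Theorem 1.3 only limits bounds that come from submodular width, and algebraic methods might go below $k/3$.

### 1.2 Detailed Results and Technical Overview

Our starting point is the algorithm of Fischer, Künnemann and Redzic [FKR26] for Maximum $k$-Coverage. They split a solution into three equal parts so that no interaction involves all three. Such an *arity-reducing hypercut* turns the problem into a triangle problem. The obstructions to it are *bundles*: groups of elements that are tied to each other and are therefore cheap to list.

#### 1.2.1 Hypercuts for queries with $k$ variables

We can afford a factor $m^{\omega/6}\ge m^{1/3}$ per variable. An atom with three or more variables is therefore a bundle that we can simply guess. A similar trade-off appears for independent sets in sparse hypergraphs [FKRS26].

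After this step every partition is a hypercut. The remaining difficulty is that a variable may have $m$ values, while the triangle step can afford only $\sqrt m$ per variable.

We solve this by keeping bundles intact *inside* the parts. After a heavy–light split [AYZ97], a star on $j$ variables with a light center has only $m^{j/2}$ assignments. Hall's theorem shows that the variables can be partitioned into such stars and heavy singletons, apart from a crown in the sense of [CFJ04]. The crown can be removed at cost $m^{1/4}$ per variable. As in [FKR26], at most two bundles then stand in the way of a balanced cut.

#### 1.2.2 Cuts versus bundles for queries with $k$ atoms

Here we need a quantitative version of the win-win argument. Measure information in units of $\log m$. Suppose that an average atom shares $b$ units with a random half of the other atoms, and split the atoms into two random halves.

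1. If $b$ is small, **the cut is thin**. It carries at most $bk/2$ units.
2. If $b$ is large, **each half is a bundle**. When we list a half in random order, each tuple is partly determined by earlier ones. By submodularity, the total cost is at most $k/2-bk/4$ units.

The smaller of the two bounds is at most $k/3$, with equality at $b=2/3$. To make this argument rigorous, we regularize the relations so that entropies bound degrees. We also guess a few influential atoms, so that a single ordering achieves the expected bounds at all steps at once.

## 2 Preliminaries

A *join query* consists of atoms $R_i(X_i)$, where $X_i$ is a set of variables and the relation $R_i$ is a set of at most $m$ assignments to $X_i$. We assume $m\ge2$. An *answer* is an assignment to all variables whose restriction to each $X_i$ lies in $R_i$. In the weighted version, each tuple has a weight in a commutative semiring, and we sum over all answers the product of the weights of their tuples. For a set $U$ of atoms we write $X_U=\bigcup_{i\in U}X_i$.

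To *guess* a set of variables means to go through a list of distinct assignments to them that contains the restriction of every answer. We substitute each assignment into the query and add up the results. A substitution takes time $O(m\log m)$ and does not enlarge any relation.

For every $\varepsilon>0$, the triangles in an $N$-vertex graph can be counted in time $O(N^{\omega+\varepsilon})$. We use $2\le\omega<2.372$.

**Hypothesis 2.1 ($k$-Clique Hypothesis).** *There are no $k\ge3$ and $\varepsilon>0$ such that $k$-cliques in $N$-vertex graphs can be detected in time $O(N^{\omega k/3-\varepsilon})$.*

A *polymatroid* is a monotone submodular set function $f$ with $f(\emptyset)=0$. The *submodular width* of a query is
$$\sup_h\ \min_{\mathcal T}\ \max_{\text{bags }F\text{ of }\mathcal T} h(F).$$
Here $h$ ranges over polymatroids on the variables with $h(X_i)\le1$ for all $i$, and $\mathcal T$ ranges over tree decompositions of the hypergraph $\{X_i\}$.

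We need two standard facts. Part (ii) of the first appears in [FMV11].

**Fact 2.2.** *Let $f$ be a polymatroid and $U$ a set.*

*(i) The differences $f(U)-f(U\setminus\{a\})$, for $a\in U$, sum to at most $f(U)$, and each is at most $f(\{a\})$.*

*(ii) If $U'$ contains each element of $U$ with probability $p$, then $\mathbb E f(U')\ge p f(U)$.*

*Proof.* Order $U$, and let $\delta_a$ be the marginal value of $a$ over its predecessors. Then $\sum_a\delta_a=f(U)$. Submodularity gives $f(U)-f(U\setminus\{a\})\le\delta_a\le f(\{a\})$ and $f(U')\ge\sum_{a\in U'}\delta_a$. ∎

**Fact 2.3 (Efron–Stein inequality; see [BLM13, Section 3.1]).** *Let $F$ be a bounded function of independent random variables $(x_a)$. For each $a$, let $F_a$ be a bounded function of the variables other than $x_a$. Then $\operatorname{Var}F\le\sum_a\mathbb E(F-F_a)^2$.*

## 3 Algorithms for Join Queries

### 3.1 Algorithm for Queries with $k$ Variables

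We prove the following reduction.

**Theorem 3.1.** *Let $t\ge3$ and $2/t\le c\le1$. Suppose that $t$-cliques in $N$-vertex graphs can be counted in time $O(N^{ct})$. Then the assignments satisfying a quantifier-free formula with $k$ variables, in a structure of size $m$, can be counted in time*
$$m^{\max\{c/2,\,1/3\}\,k+O(t)}.$$
*If all relations have arity at most two, then $1/3$ can be replaced by $1/4$.*

Taking $t=3$ and $c=(\omega+\frac1{2k})/3$ gives the upper bound of Theorem 1.1.

**Hypercuts and bundles.** Consider a join query on at most $k$ variables in which every atom has at most two variables. Intersect atoms that have the same variables. Let $G$ be the graph on the variables whose edges are the binary atoms.

Call a value $a$ of a variable $v$ *heavy* if some binary atom has more than $\sqrt m$ tuples with $v=a$, and *light* otherwise. Each variable has at most $k\sqrt m$ heavy values.

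We split the query into at most $2^k$ cases by restricting each variable to its heavy values or to its light values. In each case, every variable is of one of two kinds:

- A *heavy variable* has $O(\sqrt m)$ values.
- A *light variable* has at most $m$ values, and each of them leaves at most $\sqrt m$ values for each neighbor in $G$.

A *bundle* is either a single heavy variable, or a star in $G$ (not necessarily induced) with a light center and at least one leaf.

**Lemma 3.2.** *For a bundle $B$, we can list $O(m^{|B|/2})$ assignments to $B$ that include the restriction of every answer. If $B$ is a star and the value of its center is fixed, we can list such assignments to any $j$ of its leaves using at most $m^{j/2}$ entries.*

*Proof.* The claim is immediate for a heavy variable. For a star, choose one of the at most $m$ tuples of the atom joining the center to the first leaf. Each of the other $|B|-2$ leaves then has at most $\sqrt m$ values. The second claim follows from the same degree bound. ∎

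**Lemma 3.3.** *There is an independent set $J$ of light variables such that*

1. *its neighborhood $N(J)$ consists of heavy variables, and $|N(J)|\le|J|$;*
2. *the variables outside $J\cup N(J)$ can be partitioned into bundles.*

*Proof.* Let $L_0$ be the set of light variables that have no light neighbor. Choose $J\subseteq L_0$ maximizing $|J|-|N(J)|$. Comparing with the empty set gives the first property.

Every $J'\subseteq L_0\setminus J$ satisfies $|N(J')\setminus N(J)|\ge|J'|$, since otherwise $J\cup J'$ would be a better choice. By Hall's theorem, $L_0\setminus J$ can be matched to heavy variables outside $N(J)$. Each matching edge is a bundle.

The light variables outside $L_0$ induce a graph without isolated vertices. An inclusion-minimal edge cover of this graph partitions them into stars with at least two vertices each, and these stars are bundles. Each remaining heavy variable outside $N(J)$ is a bundle on its own. ∎

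*Proof of Theorem 3.1.* We first pass from formulas to join queries. The indicator of the formula is a multilinear integer polynomial in the indicators of its atomic subformulas. It therefore suffices to count the solutions of each monomial.

In a monomial, identify the variables that are required to be equal, and filter any relation in which a variable is repeated. Add a unary atom containing the whole domain for each variable. This gives a join query with at most $k$ variables and $O(m)$ tuples, which we treat in four steps.

**Step 1: Reduce the arity.** While some atom has at least three variables, guess these variables, using the atom's relation as the list. If $k_1$ variables are removed in total, this creates $O(m^{k_1/3})$ branches.

**Step 2: Remove the crown.** Split into heavy and light cases, and apply Lemma 3.3. Let $k_2=|J|+|N(J)|$. Guess $N(J)$, which creates $O(m^{|N(J)|/2})\le O(m^{k_2/4})$ branches.

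Each variable of $J$ now occurs only in unary atoms. We count its feasible values, record this number as a factor, and delete the variable.

**Step 3: Balance the cut.** Let $k_3$ be the number of remaining variables. Order them so that every bundle is contiguous, and cut the order into $t$ segments of length at most $\lceil k_3/t\rceil$. At most $t-1$ bundles are split, and each of them is a star. Guess their centers, which creates $O(m^{t-1})$ branches.

Let $S_1,\dots,S_t$ be the segments without these centers. Each $S_i$ consists of whole bundles and of leaves whose centers are fixed. By Lemma 3.2, we can list
$$N=O\big(m^{\lceil k_3/t\rceil/2}\big)$$
assignments to $S_i$ that include the restriction of every answer. An empty segment has one assignment.

**Step 4: Count cliques.** No atom meets three segments, so the segments form a balanced arity-reducing hypercut. Build a $t$-partite graph whose $i$-th part consists of the listed assignments to $S_i$ that satisfy all atoms inside $S_i$. Join two assignments from different parts if they satisfy all atoms between their segments. The $t$-cliques of this graph are in bijection with the answers of the current branch.

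Building the graph and counting its cliques takes time $O((m+N^{ct})\log m)$, because $ct\ge2$. The total running time is therefore
$$m^{k_1/3+k_2/4+ck_3/2+O(t)},\qquad\text{where }k_1+k_2+k_3\le k.$$
If all arities are at most two, then $k_1=0$. This proves both bounds. ∎

### 3.2 Algorithm for Queries with $k$ Atoms

We now index the atoms by $[k]=\{1,\dots,k\}$. For $i\notin U$, let $X_i(U)=X_i\cap X_U$ be the set of variables that atom $i$ shares with the atoms in $U$.

**Regularization.** Let $R$ be a nonempty relation on $X$, and let $Y\subseteq Y'\subseteq X$. Write $\pi_YR$ for the projection of $R$ to $Y$. Let $\deg_R(Y'\mid Y)$ be the largest number of elements of $\pi_{Y'}R$ that extend a single assignment to $Y$. We call $R$ *$\varepsilon$-regular* if, for all such $Y$ and $Y'$,
$$\deg_R(Y'\mid Y)\le m^{\varepsilon}\,\frac{|\pi_{Y'}R|}{|\pi_YR|}.$$

The next lemma is the uniformization technique of [ANSTV07, Mar13]; see [AC26] for a recent use. We include a proof for completeness.

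**Lemma 3.4 (Regularization Lemma).** *For fixed $\varepsilon>0$ and $X$, a nonempty relation with at most $m$ tuples can be partitioned into $O(1)$ $\varepsilon$-regular relations in time $O(m\log m)$.*

*If $R$ is $\varepsilon$-regular and $H(Y)$ is the base-$m$ entropy of the $Y$-projection of a uniformly random tuple of $R$, then*
$$\log_m\deg_R(Y'\mid Y)\le H(Y')-H(Y)+2\varepsilon.\tag{1}$$

*Proof.* Suppose regularity fails for the pair $(Y,Y')$, and let $\alpha=|\pi_{Y'}R|/|\pi_YR|$. Let $R^+$ consist of the tuples whose $Y$-projection has more than $m^{\varepsilon/2}\alpha$ extensions in $\pi_{Y'}R$. Let $R^-=R\setminus R^+$.

In $R^-$, the quantity $\deg(Y'\mid Y)$ has dropped by a factor of at least $m^{\varepsilon/2}$. In $R^+$, the quantity $\deg(Y\mid\emptyset)=|\pi_Y R^+|$ has dropped by at least the same factor. No degree increases when we pass to a subrelation.

The sum of $\log_m\deg(\cdot\mid\cdot)$ over all pairs lies in $[0,3^{|X|}]$, and it decreases by at least $\varepsilon/2$ in each nonempty part. Recursive splitting therefore stops at constant depth.

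For (1), note that $H(Y)\le\log_m|\pi_YR|$. Regularity for the pair $(Y',X)$ shows that each value of the $Y'$-projection has probability at most $m^\varepsilon/|\pi_{Y'}R|$. Hence $H(Y')\ge\log_m|\pi_{Y'}R|-\varepsilon$. Substituting both bounds into the regularity condition for $(Y,Y')$ gives (1). ∎

**Cuts and bundles.** A *plan* is a partition $[k]=Z\sqcup S\sqcup S'$ together with linear orders on $S$ and on $S'$. A *prefix* is an initial segment of one of the two orders. For $i\notin Z$, let $E_i$ be the set of atoms that precede $i$ in its order.

Suppose that each $i$ has a polymatroid $f_i$ on $[k]\setminus\{i\}$ with values in $[0,1]$. The *bundle cost* and the *cut cost* of a prefix $P$ are
$$A(P)=\sum_{i\in P}\big(1-f_i(Z\cup E_i)\big),\qquad B(P)=\sum_{i\in P}\big(f_i([k]\setminus P)-f_i(Z)\big).$$

**Lemma 3.5 (Cut or bundle).** *For all such $f_1,\dots,f_k$, there is a plan with $|Z|\le\sqrt k$ in which every prefix $P$ satisfies*
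$$\min\{A(P),B(P)\}\le k/3+O(k^{5/6}).$$

*Proof.* **Removing influential atoms.** This step resembles the conditioning used in correlation rounding [RT12]. Start with $Z=\emptyset$. While some $a\notin Z$ satisfies
$$\sum_{i\notin Z\cup\{a\}}\big(f_i(Z\cup\{a\})-f_i(Z)\big)>\sqrt k,$$
add $a$ to $Z$. The potential $\sum_{i\notin Z}(1-f_i(Z))$ starts at $k$, is nonnegative, and drops by more than $\sqrt k$ in each step. Thus $|Z|\le\sqrt k$ at the end.

Let $I=[k]\setminus Z$. For $i\in I$ and $U\subseteq I\setminus\{i\}$, put $\tilde f_i(U)=f_i(Z\cup U)-f_i(Z)$. These functions are polymatroids with values in $[0,1]$, and
$$\sum_{i\in I\setminus\{a\}}\tilde f_i(\{a\})\le\sqrt k\qquad\text{for every }a\in I.\tag{2}$$

**A random plan.** Give each $i\in I$ an independent uniform time $x_i\in[0,1]$, and let $P_y=\{i\in I:x_i\le y\}$. Let $S=P_{1/2}$, ordered by increasing time, and let $S'=I\setminus S$, ordered by decreasing time. The two sides have the same distribution, so we compute expectations only for $S$.

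Define
$$g(y)=\sum_{i\in I}\mathbb E\,\tilde f_i(P_y\setminus\{i\}),\qquad\beta=g(1/2).$$
Fact 2.2(ii) gives $g(py)\ge p\,g(y)$ for $p\in[0,1]$. Hence $g(y)\ge2y\beta$ for $y\le1/2$, and $g(y)\le2y\beta$ for $y\ge1/2$.

Let $D=\sum_{i\in S}\tilde f_i(E_i)$, so that $A(S)\le|S|-D$. Conditioning on $x_i$ in each summand gives
$$\mathbb E D=\int_0^{1/2}g(y)\,dy\ge\frac\beta4.\tag{3}$$
For $y\le1/2$ we have $B(P_y)=\sum_{i\in P_y}\tilde f_i(I\setminus P_y)$, and therefore
$$\mathbb E B(P_y)=y\,g(1-y)\le2y(1-y)\beta\le\frac\beta2.\tag{4}$$

**Concentration.** Let $F$ be $D$ or one of the $B(P_y)$. Then $F=\sum_{i\in I}\chi_i\tilde f_i(U_i)$, where $\chi_i\in\{0,1\}$ depends only on $x_i$, and whether $j\in U_i$ depends only on $x_i$ and $x_j$. Consequently,
$$F_a=\sum_{i\in I\setminus\{a\}}\chi_i\tilde f_i(U_i\setminus\{a\})$$
does not depend on $x_a$. By Fact 2.2(i) and (2),
$$0\le F-F_a\le1+\sqrt k,\qquad\sum_{a\in I}(F-F_a)\le2F\le2k.$$
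Fact 2.3 now gives $\operatorname{Var}F\le2k(1+\sqrt k)=O(k^{3/2})$. Also, each $|P_y|$ has variance at most $k$.

Let $L=\lceil k^{1/6}\rceil$, and fix the checkpoints $y_\ell=\ell/(2L)$ for $0\le\ell\le L$. Consider the random variables $D$, $B(P_{y_\ell})$ and $|P_{y_\ell}|$, together with their counterparts for $S'$. There are $O(L)$ of them. By Chebyshev's inequality and a union bound, there is an outcome in which all of them are within $O(\sqrt L\,k^{3/4})=O(k^{5/6})$ of their expectations. Fix this outcome.

**Case 1: $\beta\ge2k/3$.** All summands of $A$ are nonnegative. By (3), every prefix $P$ of $S$ satisfies
$$A(P)\le A(S)\le k/2-\beta/4+O(k^{5/6})\le k/3+O(k^{5/6}).$$

**Case 2: $\beta<2k/3$.** Let $P$ be a prefix of $S$, and let $P^*$ be the largest checkpoint set $P_{y_\ell}$ contained in $P$. Then $|P\setminus P^*|\le k/(2L)+O(k^{5/6})=O(k^{5/6})$.

In passing from $P^*$ to $P$, the existing summands of $B$ do not increase, by monotonicity. Each new summand is at most $1$. By (4),
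$$B(P)\le B(P^*)+|P\setminus P^*|\le\beta/2+O(k^{5/6})\le k/3+O(k^{5/6}).$$

In both cases, the same argument applies to the prefixes of $S'$. ∎

**Executing a plan.** For a prefix $P$, define its boundary as
$$\partial P=(X_P\cap X_{[k]\setminus P})\setminus X_Z.$$
Note that $\partial S=\partial S'$. For every consistent choice of tuples for the atoms in $Z$, let $z$ be the resulting assignment to $X_Z$, and do the following.

1. For each prefix $P$, compute a table $T_P$. For an assignment $b$ to $\partial P$, the entry $T_P(b)$ is the total weight of the assignments to $X_P$ that agree with $b$ and $z$ and satisfy the atoms in $P$. The weight is the product over the atoms in $P$. We store $b$ only if such an assignment exists.
2. Compute $\sum_bT_S(b)\,T_{S'}(b)$, multiply it by the weights of the chosen tuples, and add the result to the output.

Every plan gives the correct output, because the two sides share only variables in $\partial S\cup X_Z$.

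The table $T_\emptyset$ has one entry, equal to $1$. If atom $i$ follows the prefix $P$, then $X_i\cap X_P\subseteq\partial P\cup X_Z$ and $\partial(P\cup\{i\})\subseteq\partial P\cup X_i$. We can therefore obtain $T_{P\cup\{i\}}$ by combining each entry of $T_P$ with each compatible tuple of $R_i$, projecting, and summing. The whole plan runs in time
$$O\big(m^{|Z|+1}\log m\cdot\max_{z,P}|T_P|\big).\tag{5}$$

*Proof of Theorem 1.2.* We may assume that no relation is empty. Apply Lemma 3.4 to every relation with $\varepsilon=1/k$. By distributivity, it suffices to solve a constant number of instances in which all relations are regular. For each instance, we run all of the constantly many plans in an interleaved fashion and stop when the first one finishes. It remains to show that some plan is fast.

Let $H_i$ be the entropy function of $R_i$, and put $f_i(U)=H_i(X_i(U))$. Entropy is a polymatroid, and $H_i(X_i)\le1$. Moreover,
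$$X_i(U\cup U')=X_i(U)\cup X_i(U'),\qquad X_i(U\cap U')\subseteq X_i(U)\cap X_i(U').$$
Hence each $f_i$ is a polymatroid with values in $[0,1]$. Take the plan given by Lemma 3.5, and fix $z$ and a prefix $P$. We bound $|T_P|$ in two ways.

*As a bundle.* Choose the tuples of the atoms in $P$ in order. When we reach atom $i$, the variables $X_i(Z\cup E_i)$ are already fixed. By (1),
$$|T_P|\le\prod_{i\in P}\deg_{R_i}\big(X_i\mid X_i(Z\cup E_i)\big)\le m^{A(P)+2}.$$

*As a cut.* Together with $z$, a stored assignment $b$ gives values to the sets $X_i([k]\setminus P)$ for $i\in P$, and these values determine $b$. Each of them is a projection of a tuple of $R_i$ that agrees with $z$. By (1),
$$|T_P|\le\prod_{i\in P}\deg_{R_i}\big(X_i([k]\setminus P)\mid X_i(Z)\big)\le m^{B(P)+2}.$$

Every table therefore has size at most $m^{k/3+O(k^{5/6})}$. Since $|Z|\le\sqrt k$, the theorem follows from (5). ∎

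## 4 Lower Bounds via Cliques and Submodular Width

The lower bound in Theorem 1.1 is the usual dense clique instance.

**Proposition 4.1.** *Suppose that, for some $k\ge3$ and $\varepsilon>0$, all queries with $k$ variables can be counted in time $O(m^{\omega k/6-\varepsilon})$. Then the $k$-Clique Hypothesis is false.*

*Proof.* An $N$-vertex graph is a structure of size $O(N^2)$, and $k$-Clique is a query with $k$ variables. We would detect $k$-cliques in time $O(N^{\omega k/3-2\varepsilon})$. ∎

This completes the proof of Theorem 1.1.

For the unconditional version, let $c^*$ be the infimum of all $c$ such that, for some $t\ge\max\{3,2/c\}$, $t$-cliques can be counted in time $O(N^{ct})$. Let $\theta^*$ be the infimum of all $\theta$ such that, for all large $k$, every query with $k$ variables can be counted in time $O(m^{\theta k})$. Theorem 3.1 and the instance above give the following.

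**Corollary 4.2.** *We have $c^*/2\le\theta^*\le\max\{c^*/2,\,1/3\}$. For relations of arity at most two, $1/3$ can be replaced by $1/4$.*

Next we prove the lower bound in Theorem 1.3.

**Lemma 4.3.** *For $k\ge3$, there is a query with $k$ atoms and submodular width at least $k/3$.*

*Proof.* Let the variables be the edges of the complete graph on $[k]$, and let $X_i$ be the set of edges at vertex $i$. For a set $F$ of edges, let $d_F(v)$ be the degree of $v$ in $F$, and define
$$h(F)=\sum_{v\in[k]}\min\left\{\frac13,\ \frac{2\,d_F(v)}{3(k-1)}\right\}.$$
Each summand is a truncated modular function, so $h$ is a polymatroid. Also $h(X_i)=\frac13+(k-1)\cdot\frac{2}{3(k-1)}=1$.

Take any tree decomposition, and assign each atom to a node whose bag contains its variables. Choose a node $\tau$ whose removal leaves components with at most $k/2$ assigned atoms each. Let $F$ be the bag of $\tau$.

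The edge $ij$ belongs to $F$ unless the atoms $i$ and $j$ are assigned to the same component. Hence $d_F(v)\ge k/2$ for every $v$, which gives $h(F)=k/3$. ∎

## 5 Further Applications: Submodular Width and Boxes

*Proof of Theorem 1.3.* By Lemma 4.3, only the upper bound remains. Let $h$ be a polymatroid with $h(X_i)\le1$ for all $i$. Apply Lemma 3.5 to the functions $f_i(U)=h(X_i(U))$.

Arrange the atoms outside $Z$ along a path, with $S$ in its order followed by $S'$ in reverse order. Give atom $i$ the bag $X_Z\cup\partial E_i\cup X_i$. A variable outside $X_Z$ occurs exactly in the bags from the first atom containing it to the last. So this is a path decomposition.

Let $P$ be a prefix. Add the sets $X_i$, for $i\in P$, to $X_Z$ in order. By submodularity, the $i$-th set increases $h$ by at most $h(X_i)-h(X_i(Z\cup E_i))$. Therefore
$$h(X_Z\cup\partial P)\le h(X_Z\cup X_P)\le|Z|+A(P).$$
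Alternatively, add the sets $X_i([k]\setminus P)$, which cover $\partial P$. The $i$-th set increases $h$ by at most $f_i([k]\setminus P)-f_i(Z)$. Therefore
$$h(X_Z\cup\partial P)\le|Z|+B(P).$$
Each $E_i$ is a prefix, so every bag has value at most $\sqrt k+k/3+O(k^{5/6})+1$. ∎

*Proof of Corollary 1.4.* We use the standard range-tree decomposition of comparisons, as in [Cha23]. Describe each box by its $2d$ endpoints and a unique identifier. Replace all these numbers by their ranks, written with $\lambda=O(\log n)$ bits.

Whether an ordered $k$-tuple consists of distinct boxes forming a labeled induced copy of $H$ depends only on the outcomes ($<$, $=$ or $>$) of constantly many comparisons. Each comparison is between numbers of two different positions in the tuple. We count separately for each admissible list of outcomes.

An equality is expressed by a variable shared by the two positions. An inequality $a<b$ holds if and only if there is an $\ell<\lambda$ such that $a$ and $b$ have the same first $\ell$ bits, and their next bits are $0$ and $1$, respectively. This $\ell$ is unique. Once $\ell$ is fixed, the inequality becomes a shared variable for the common prefix, plus one condition on each of the two boxes.

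Fixing $\ell$ for every inequality gives $\lambda^{O(1)}$ join queries with $k$ atoms. Each atom has one tuple for every box that meets its conditions, and the identifier of the box is a private variable. We apply Theorem 1.2 to each query, add the results, and divide by the number of automorphisms of $H$. ∎

## References

- [AC26] M. Abo Khamis, H. Chen. Guanaco: A global-uniformity algorithm for near-submodular-width conjunctive query evaluation. arXiv:2610.05440.
- [AHS25] M. Abo Khamis, X. Hu, D. Suciu. Fast matrix multiplication meets the submodular width. *Proc. ACM Manag. Data* 3(2), 2025.
- [AK26] P. Agrawal, B. Komarath. Faster algorithms for finding small induced patterns in sparse host graphs. arXiv:2610.00567.
- [ANS17] M. Abo Khamis, H. Q. Ngo, D. Suciu. What do Shannon-type inequalities, submodular width, and disjunctive Datalog have to do with one another? PODS 2017.
- [ANS26] M. Abo Khamis, H. Q. Ngo, D. Suciu. Query optimization and evaluation via information theory: A tutorial. arXiv:2604.04893.
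- [ANSTV07] N. Alon, I. Newman, A. Shen, G. Tardos, N. Vereshchagin. Partitioning multi-dimensional sets in a small number of "uniform" parts. *European J. Combin.* 28, 2007.
- [AYZ97] N. Alon, R. Yuster, U. Zwick. Finding and counting given length cycles. *Algorithmica* 17, 1997.
- [BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
- [CFJ04] B. Chor, M. Fellows, D. Juedes. Linear kernels in linear time, or how to save $k$ colors in $O(n^2)$ steps. WG 2004.
- [Cha23] T. M. Chan. Finding triangles and other small subgraphs in geometric intersection graphs. SODA 2023. arXiv:2211.05345.
- [EG04] F. Eisenbrand, F. Grandoni. On the complexity of fixed parameter clique and dominating set. *Theoret. Comput. Sci.* 326, 2004.
- [Fis26] N. Fischer. The hyperclique hypothesis is false. arXiv:2611.03880.
- [FKR26] N. Fischer, M. Künnemann, M. Redzic. Conditionally tight algorithms for Maximum $k$-Coverage and Partial $k$-Dominating Set via arity-reducing hypercuts. arXiv, January 2026.
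- [FKRS26] T. Fritsch, M. Künnemann, M. Redzic, J. Stieß. When does sparsity help for $k$-independent set in hypergraphs and other Boolean CSPs? 2026.
- [FMV11] U. Feige, V. Mirrokni, J. Vondrák. Maximizing non-monotone submodular functions. *SIAM J. Comput.* 40, 2011.
- [KKM00] T. Kloks, D. Kratsch, H. Müller. Finding and counting small induced subgraphs efficiently. *Inform. Process. Lett.* 74, 2000.
- [Mar13] D. Marx. Tractable hypergraph properties for constraint satisfaction and conjunctive queries. *J. ACM* 60(6), 2013.
- [NP85] J. Nešetřil, S. Poljak. On the complexity of the subgraph problem. *Comment. Math. Univ. Carolin.* 26, 1985.
- [Ope26a] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.
- [Ope26b] OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
- [RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
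- [VWWY15] V. Vassilevska Williams, J. R. Wang, R. Williams, H. Yu. Finding four-node subgraphs in triangle time. SODA 2015.

## A Baseline Algorithms

**Proposition A.1 (folklore).** *A join query with $k$ variables, or with $k$ atoms, can be counted in time $m^{k/2+O(1)}$.*

*Proof.* For $k$ variables, repeatedly guess the variables of an atom that has at least two of them. This creates at most $m^{k/2}$ branches. In each branch only unary atoms remain, so the count is a product over the variables.

For $k$ atoms, split the atoms into two halves and list the at most $m^{\lceil k/2\rceil}$ answers of each half. Sort both lists by the variables that the halves share, and count the matching pairs. ∎
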